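\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lv}{lv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\title[Galvin's property for order types]{Galvin's property for order types and partition relations at successors of measurable cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

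\begin{document}

\begin{abstract}
Foreman and Hajnal proved that a measurable cardinal $\kappa$ satisfies $\kappa^+\rightarrow(\alpha)^2_2$ for all $\alpha$ below a certain ordinal $\Omega<\kappa^+$. We show that their theorem does not extend to all $\alpha<\kappa^+$. In $L[U]$ we have $\kappa^+\nrightarrow(\Omega\cdot\kappa^5)^2_2$, and there is a counterexample at every measurable cardinal unless $0^\dagger$ exists. The proof also yields the failure of a version of Galvin's property for order types. The same method shows that, unless $0^\sharp$ exists, every weakly compact $\kappa$ satisfies $\kappa^+\nrightarrow(\kappa^6)^2_2$ and $\binom{\kappa^+}{\kappa}\nrightarrow\binom{\kappa^\omega}{\kappa}_\omega$. The last relation answers questions of Hajnal and Larson and of Garti and Shelah.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kappa$ be an infinite cardinal and let $\alpha<\kappa^+$. The relation $\kappa^+\rightarrow(\alpha)^2_n$ asserts that every coloring of $[\kappa^+]^2$ with $n$ colors has a homogeneous set of order type $\alpha$. Baumgartner and Hajnal \cite{BH} proved that for $\kappa=\omega$ it holds for all countable $\alpha$ and all finite $n$. The problem of extending this to uncountable $\kappa$ goes back to Erd\H{o}s and Hajnal \cite{EH}. Cardinal arithmetic is not enough, since Rebholz \cite{Reb} showed that $\omega_2\nrightarrow(\omega_1+\omega)^2_2$ in $L$.

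At large cardinals the known results are positive. Baumgartner, Hajnal and Todor\v{c}evi\'c \cite{BHT} obtained all $\alpha<\kappa\cdot 2$ for inaccessible $\kappa$. For measurable $\kappa$, Foreman and Hajnal \cite{FH} obtained all $\alpha<\Omega$, where $\Omega<\kappa^+$ is a very large ordinal, closed under the primitive recursive operations. Their work left open whether measurability yields every $\alpha<\kappa^+$.

We answer this in the negative. In $L[U]$, the ordinal of Foreman and Hajnal is the least $\Omega$ such that $V_\kappa\subseteq L_\Omega[U]$ (see \cite{FH} and \cite[\S5]{HL}), and this is the only description of it that we use. Our main result, Corollary~\ref{cor:measurable}, says that the measurable cardinal of $L[U]$ satisfies
\[
\kappa^+\nrightarrow(\Omega\cdot\kappa^5)^2_2\qquad\text{and}\qquad\kappa^+\nrightarrow[\Omega\cdot\kappa^\omega]^2_\omega .
\]
So the Foreman--Hajnal theorem is optimal there up to a factor of $\kappa^5$. Moreover, if a measurable $\kappa$ satisfies $\kappa^+\rightarrow(\alpha)^2_2$ for all $\alpha<\kappa^+$, then $0^\dagger$ exists.

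Our results are related to the paper of Benhamou, Garti and Poveda \cite{BGP}. A filter over $\kappa$ has \emph{Galvin's property} if among any $\kappa^+$ of its members there are $\kappa$ whose intersection is in the filter. In \cite[\S3]{BGP} a positive ordinary partition relation is derived from a form of this property, and families that violate it strongly are proposed as a source of negative relations. Theorem~\ref{thm:galvin} gives an analogous violation, measuring both the subfamilies and their intersections by order type. In $L[U]$ every $\kappa$-complete ultrafilter over $\kappa$ has Galvin's property, because it is equivalent to a finite power of $U$ \cite{BG}. A local form of the same classification makes the version for order types fail.

In \S2 we prove this local classification. We use it to let an ordinal $x$ choose, for $y>x$, a bound on the collapse of a small hull of $y$. Along any $\omega_1$-sequence of $y$'s the choice is eventually constant, except for a set of $x$'s of small order type (Theorem~\ref{thm:bounds}). In \S3 we walk down from these bounds. The lengths of the walks give the failure of Galvin's property (Theorem~\ref{thm:galvin}), and an oscillation count reduces the number of colors to two (Theorem~\ref{thm:osc}).

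The argument also works in $L$, where it settles a problem on polarized relations. By work of Hajnal \cite{Haj} and Chudnovskii \cite{Chu}, a measurable $\kappa$ satisfies $\binom{\kappa^+}{\kappa}\rightarrow\binom{\alpha}{\kappa}_{\theta}$ for all $\alpha<\kappa^+$ and $\theta<\kappa$. Chudnovskii stated without proof that weak compactness suffices. Jones \cite{Jon} confirmed this when $\theta$ is finite or $\alpha<\kappa^\omega$. The first remaining case is \cite[Question~8.3]{HL}. Garti and Shelah \cite{GS} suggested attacking it by combining the Milner--Rado paradox with slim Kurepa trees, and asked whether the relation holds at least for ineffable $\kappa$. By Corollary~\ref{cor:wc}, if $0^\sharp$ does not exist then every weakly compact $\kappa$, ineffable or not, satisfies
\[
\binom{\kappa^+}{\kappa}\nrightarrow\binom{\kappa^\omega}{\kappa}_\omega\qquad\text{and}\qquad\kappa^+\nrightarrow(\kappa^6)^2_2 .
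\]

\smallskip

Products and powers of order types are ordinal operations. We write $\lambda\nrightarrow[\alpha]^2_\omega$ if some $c\colon[\lambda]^2\rightarrow\omega$ takes every value on the pairs of every set of order type $\alpha$. We write $\binom{\lambda}{\beta}\rightarrow\binom{\alpha}{\gamma}_\theta$ if every $c\colon\lambda\times\beta\rightarrow\theta$ is constant on some $A\times B$ with $\otp(A)=\alpha$ and $\otp(B)=\gamma$. A \emph{$\square_\nu$-sequence} is a sequence $\langle C_\beta\mid\beta<\nu^+\rangle$ such that $C_{\beta+1}=\{\beta\}$ and, for limit $\beta$, the set $C_\beta$ is a club in $\beta$ of order type at most $\nu$ with $C_\gamma=C_\beta\cap\gamma$ at each of its limit points $\gamma$. Our general references are \cite{HL} for partition relations and \cite{Kan} for large cardinals.

\section{Choosing bounds in $L$ and in $L[U]$}

Until Corollary~\ref{cor:measurable} we assume:
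\begin{itemize}
\item[$(*)$] $\kappa$ is weakly compact, $U$ is either empty or a normal measure over $\kappa$, and $(\kappa^+)^{L[U]}=\kappa^+$.
\end{itemize}
The case $U=\emptyset$ is the case of $L$. For $\nu<\kappa$, the symbol $\nu^+$ denotes the successor of $\nu$ in $L[U]$, while $\omega_1$ and $\omega_2$ are those of $V$. The word ``least'' refers to the canonical well-ordering of $L[U]$. Recall that $L_{\kappa^+}[U]=H(\kappa^+)^{L[U]}$.

\subsection{Squares, iterations and hulls}

We quote three standard facts. The first two express the local definability of the canonical square sequences, and they are our only use of fine structure.

\begin{fact}\label{fact:C}
In $L[U]$ there are $\square_\nu$-sequences $\vec C^\nu$, for the uncountable cardinals $\nu\leq\kappa$, and an expansion $\N$ of $(L_{\kappa^+}[U],\in,U,\vec C^\kappa)$ by finitely many predicates, with the following property. If $X\in L[U]$, $X\prec\N$, $X\cap\kappa=\nu<\kappa$ and $\pi$ is the transitive collapse of $X$, then $\pi(C^\kappa_\beta)=C^\nu_{\pi(\beta)}$ for every ordinal $\beta\in X$.
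\end{fact}

These sequences are derived from the canonical global square sequence. See \cite[\S5]{Jen} for $L$. For nonempty $U$, present $L[U]$ as a core model $J^E$, put $E$ into $\N$, and see \cite{JZ} or \cite[\S3]{KW}. The set $C^\nu_\beta$ is computed, uniformly in $\nu$ and $\beta$, inside any $\mathsf{ZFC}^-$ level of the hierarchy in which $|\beta|\leq\nu$. The ordinal $X\cap\kappa$ is a limit cardinal of $L[U]$, so by condensation \cite{Zem} the collapse of $X$ is such a level.

\begin{fact}\label{fact:D}
There are a $\square_\kappa$-sequence $\vec D\in L[U]$ and a formula that defines the function $\vec D\rest\eta$ over $(L_\eta[U],\in,U)$ whenever $\kappa<\eta\leq\kappa^+$ and this structure satisfies $\mathsf{ZFC}^-$ and ``$\kappa$ is the largest cardinal''. In particular $D_\gamma\in L_\eta[U]$ for all $\gamma<\eta$.
\end{fact}

This is Jensen's construction relativized to the predicate $U$; see \cite[\S5]{Jen} and \cite{BJW}. It needs condensation only for hulls that include $\kappa+1$, and those collapse to levels of the same hierarchy.

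Suppose $U\neq\emptyset$. Call a transitive structure \emph{small} if it has size less than $\kappa$ and embeds elementarily into $(L_{\kappa^+}[U],\in,U)$. The next fact belongs to Kunen's theory of iterated ultrapowers; see \cite{Kun} and \cite[\S\S19--20]{Kan}.

\begin{fact}\label{fact:it}
Let $R$ be small, with largest cardinal $\nu$. Then $R$ is iterable, and its $\kappa$-th iterate is $(L_{\eta(R)}[U],\in,U)$ for some $\eta(R)<\kappa^+$. The iteration map $i_R$ is elementary and cofinal, has critical point $\nu$, and sends $\nu$ to $\kappa$. All iterates of $R$ have the same subsets of $\nu$. If $R$ embeds elementarily into a small $R'$, then $\eta(R)\leq\eta(R')$.
\end{fact}

\begin{definition}
If $U=\emptyset$, let $\Gamma=\kappa$. Otherwise let $\Gamma=\sup\{\eta(R)+1\mid R\text{ is small}\}$.
\end{definition}

\begin{remark}\label{rem:Gamma}
There are only $\kappa$ small structures, so $\Gamma<\kappa^+$. If $U\neq\emptyset$ and $V=L[U]$, then $\Gamma\leq\Omega$. Indeed, let $R$ be small and let $\theta$ be a regular cardinal with $|R|<\theta<\kappa$. The $\theta$-th iterate of $R$ has size $\theta$ and largest cardinal $\theta$. So $L_{\eta(R)}[U]$ contains only $\theta$ subsets of $\theta$, and $\eta(R)<\Omega$.
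\end{remark}

We write $\Hull$ for the Skolem hull in $\N$. Let $Z$ be the club of those $y\in(\kappa,\kappa^+)$ for which $N_y:=L_y[U]$ is an elementary substructure of $\N$. For $y\in Z$ let $e_y\colon\kappa\rightarrow N_y$ be the least bijection, and put
\[
X_y(\nu)=e_y``\nu,\qquad E_y=\{\nu<\kappa\mid X_y(\nu)\prec\N\text{ and }X_y(\nu)\cap\kappa=\nu\}.
\]
Then $E_y$ is a club in $\kappa$. Both $e_y$ and $E_y$ are definable in $\N$ from $y$. Consequently,
\begin{equation}\label{eq:coh}
\nu\in E_y\text{ and }z\in Z\cap X_y(\nu)\ \Longrightarrow\ \nu\in E_z\text{ and }X_z(\nu)=X_y(\nu)\cap N_z .
\end{equation}
For $\nu\in E_y$ let $\hgt_\nu(y)=\otp(X_y(\nu)\cap y)$, an ordinal below $\nu^+$. In the situation of \eqref{eq:coh}, the collapse of $X_y(\nu)$ sends $z$ to $\hgt_\nu(z)$.

For $a\in N_y$ let $\lv_y(a)$ be the largest $\nu\in E_y$ with $a\notin X_y(\nu)$, or $0$ if there is none. Finally, let $G_y=\emptyset$ if $U=\emptyset$, and otherwise let
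\[
G_y=\Big\{\nu\in E_y\ \Big|\ \nu\in\bigcap(U\cap X_y(\nu))\Big\}.
\]
In the second case $G_y\in U$ by normality.

\subsection{Eventually constant bounds}

A \emph{bound} for $y\in Z$ is a pair $(\nu,\xi)$ with $\nu\in E_y$ and $\hgt_\nu(y)<\xi<\nu^+$. The usual construction of $\diamondsuit^+$ in $L$ assigns a single $\xi$ to each $\nu$. At a measurable cardinal no such assignment can serve every $y$ on a club, so we let each $x<y$ compute a bound of its own. The following lemma says that adjoining a point to a hull produces a bound for the hull, unless the point is generated by $U$.

\begin{lemma}\label{lem:rigid}
Let $A\subseteq Z$ have order type $\omega_1$ and be closed in $\sigma=\sup A$. Suppose that $\nu\in E_y$ and $A\cap y\subseteq X_y(\nu)$ for all $y\in A$. Let $y_0\in A$ and $a\in N_{y_0}$ satisfy $\lv_{y_0}(a)=\nu$. Put
\[
X=\bigcup_{y\in A}X_y(\nu),\qquad\delta=\otp(X\cap\sigma),\qquad Y=\Hull(X\cup\{\nu,a\}).
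\]
If $Y\cap\nu^+\subseteq\delta$, then $\nu\in G_y$ for all $y\in A$, and $a=f(\nu)$ for some function $f\in X$.
\end{lemma}

\begin{proof}
By \eqref{eq:coh} we have $X\prec Y\prec N_\sigma$. Keep only the predicates $\in$ and $U$, and let $\pi_X\colon X\rightarrow P$ and $\pi_Y\colon Y\rightarrow Q$ be the transitive collapses. The map $j=\pi_Y\circ\pi_X^{-1}\colon P\rightarrow Q$ is elementary and cofinal, with critical point $\nu$.

Let $\langle\gamma_\iota\mid\iota<\omega_1\rangle$ enumerate $\pi_X``A$. This sequence is continuous and cofinal in $\delta$. A limit point of $A$ below $\sigma$ has cofinality less than $\kappa$ in $L[U]$, so for limit $\iota$ the cofinality of $\gamma_\iota$ in $P$ is less than $\nu$. Using the maps $e_y$, we see that each element of $P$ is definable in $P$ from $\gamma_\iota$ and an ordinal below $\nu$, for all large $\iota$.

\begin{claim}
$U\neq\emptyset$.
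\end{claim}

\begin{proof}[Proof of claim]
Otherwise $P=L_\delta$, and $Q$ is a level of $L$ with $(\nu^+)^Q\leq\delta$. So every subset of $\nu$ in $Q$ belongs to $P$. Let $W=\{S\in\mathcal P(\nu)\cap P\mid\nu\in j(S)\}$. If $\langle S_\zeta\mid\zeta<\nu\rangle\in P$, then $\{\zeta<\nu\mid S_\zeta\in W\}$ is in $Q$, hence in $P$. Therefore $W\cap L_\gamma\in P$ for all $\gamma<\delta$.

Since $\delta$ has uncountable cofinality, there is a limit $\iota$ for which $(L_{\gamma_\iota},\in,W\cap L_{\gamma_\iota})$ is amenable. In $P$, the set $W\cap L_{\gamma_\iota}$ is a countably complete normal $L_{\gamma_\iota}$-ultrafilter. Applying $\pi_X^{-1}$, we find in $L$ an amenable, countably complete normal $L_y$-ultrafilter over $\kappa$, for some $y\in A$. Such an ultrafilter is iterable and yields $0^\sharp$, which is impossible in $L$.
\end{proof}

Thus $P$ and $Q$ are small. Let $\eta=\eta(P)$ and $\eta'=\eta(Q)$, so that $\eta\leq\eta'$. Both $i_P$ and $i_Q\circ j$ fix the ordinals below $\nu$. Hence they send $\langle\gamma_\iota\mid\iota<\omega_1\rangle$ pointwise to continuous sequences, cofinal in $\eta$ and $\eta'$ respectively.

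\begin{claim}
$\eta=\eta'$.
\end{claim}

\begin{proof}[Proof of claim]
Suppose $\eta<\eta'$, and let $\vec D$ be as in Fact~\ref{fact:D}. For limit $\iota$, the ordinal $\otp(D_{i_P(\gamma_\iota)})$ has countable cofinality, so it is below $\kappa$. It lies in the range of $i_P$, so it is below $\nu$. For club many $\iota$, the ordinal $i_P(\gamma_\iota)$ is a limit point of $D_\eta$. By coherence, $\otp(D_\eta)\leq\nu$.

Now $D_\eta\in L_{\eta'}[U]$. So the Skolem hull of $\nu\cup D_\eta$ in $(L_\eta[U],\in,U)$ belongs to $L_{\eta'}[U]$, where it is a surjective image of $\nu$. This hull contains $i_P(\gamma_\iota)$ for unboundedly many $\iota$, so it includes the range of $i_P$. Hence $L_{\eta'}[U]$ contains a well-ordering of $\nu$ of order type at least $\delta$. This well-ordering belongs to $Q$ by Fact~\ref{fact:it}, and then to $Y$ because $\nu+1\subseteq Y$. This contradicts $Y\cap\nu^+\subseteq\delta$.
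\end{proof}

Two continuous cofinal $\omega_1$-sequences in $\eta$ agree on a club. So $i_P$ and $i_Q\circ j$ agree at unboundedly many $\gamma_\iota$, and therefore $i_P=i_Q\circ j$. The critical point of $i_Q$ is $j(\nu)>\nu$. If $S\in U\cap X$, then $\nu\in i_P(\pi_X(S))$, so $\nu\in\pi_Y(S)$ and $\nu\in S$. Thus $\nu\in G_y$ for all $y\in A$.

For the same reason $j(\bar f)(\nu)=i_P(\bar f)(\nu)$ for all $\bar f\colon\nu\rightarrow\nu$ in $P$. These values form an initial segment of the ordinals, namely the image of $\nu$ in the first ultrapower of $P$. Let $\zeta=e_{y_0}^{-1}(a)\in Y$, and let $g\in X$ be the function $\beta\mapsto\min(E_{y_0}\setminus(\beta+1))$. As $\lv_{y_0}(a)=\nu$, we have $\zeta<g(\nu)$, that is, $\pi_Y(\zeta)<j(\pi_X(g))(\nu)$. So $\pi_Y(\zeta)=j(\bar f)(\nu)$ for some $\bar f\in P$. The function $f=e_{y_0}\circ\pi_X^{-1}(\bar f)$ is as required.
\end{proof}

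\begin{theorem}\label{thm:bounds}
There is a partial function $h$ on the pairs $x<y$ with $y\in Z$, whose value $h(x,y)$ is a bound for $y$, with the following property. Let $A\subseteq Z$ have order type $\omega_1$ and let $\mu<\kappa$. Then for every $x<\sup A$ outside a set of order type less than $\Gamma$, there is a pair $(\nu,\xi)$ with $\nu\geq\mu$ such that $h(x,y)=(\nu,\xi)$ for all large $y\in A$.
\end{theorem}

\begin{proof}
Fix $y\in Z$. We define $h(a,y)$ for arbitrary $a\in N_y$, by recursion on $\nu=\lv_y(a)$. If $\nu=0$ it is undefined. Otherwise there are two cases.

\smallskip

(a) Suppose that $\nu\in G_y$ and $a=f(\nu)$ for some function $f\in X_y(\nu)$. Take the least such $f$. Then $\lv_y(f)<\nu$, and we let $h(a,y)=h(f,y)$ if the latter is defined.

\smallskip

(b) Suppose that (a) does not apply. Let $S_y$ be the set of $z\in(Z\cap X_y(\nu))\cup\{y\}$ with $a\in N_z$. For $z\in S_y$ put
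\[
u(z)=\max\{\hgt_\nu(z)+1,\ \nu^+\cap\Hull(X_z(\nu)\cup\{\nu,a\})\}.
\]
This is an ordinal below $\nu^+$. By recursion, call $z\in S_y$ a \emph{checkpoint} if $u(z')\leq\hgt_\nu(z)$ for all checkpoints $z'<z$. Whether or not $y$ is a checkpoint, some checkpoint $z$ satisfies $u(z)>\hgt_\nu(y)$. This $z$ is necessarily the last checkpoint. Let $h(a,y)=(\nu,u(z))$.

\smallskip

Now let $A$ and $\mu$ be given. We may assume that $A$ is closed in $\sigma=\sup A$. Increasing $\mu$, we may also assume that $\mu\in E_y$ and $A\cap y\subseteq X_y(\mu)$ for all $y\in A$. By \eqref{eq:coh}, the sets $E_y\setminus\mu$ and $G_y\setminus\mu$ decrease as $y$ increases in $A$. Put
\[
X(\nu)=\bigcup_{y\in A}X_y(\nu),\qquad G=\bigcap_{y\in A}G_y\setminus\mu,\qquad B=\Hull(X(\mu)\cup G).
\]

\begin{claim}
$\otp(B\cap\kappa^+)<\Gamma$.
\end{claim}

\begin{proof}[Proof of claim]
If $U=\emptyset$, then $B=X(\mu)$ has size less than $\kappa$. Suppose $U\neq\emptyset$, so that $G\in U$. Every element of $B$ has the form $f(\nu_1,\dots,\nu_n)$ with $f\in X(\mu)$ and $\nu_1<\dots<\nu_n$ in $G$. Let $S\in X(\mu)$ be a subset of $[\kappa]^n$. Its section at $(\nu_1,\dots,\nu_{n-1})$ lies in $X(\nu_n)$, so it contains $\nu_n$ if and only if it belongs to $U$. By induction on $n$, we get that $(\nu_1,\dots,\nu_n)\in S$ if and only if $S\in U^n$.

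Let $R$ be the collapse of $X(\mu)$. The critical points of the iteration of $R$ satisfy the corresponding equivalence and generate the $\kappa$-th iterate over the range of $i_R$. Matching them in order with the elements of $G$ gives an isomorphism between $L_{\eta(R)}[U]$ and $B$. So $\otp(B\cap\kappa^+)=\eta(R)<\Gamma$.
\end{proof}

We show that the conclusion holds for every $a\in N_\sigma\setminus B$. If $y\in A$ and $a\in N_y$, then $\lv_y(a)\geq\mu$. By \eqref{eq:coh}, $\lv_y(a)$ does not increase with $y$. So it has an eventual value $\nu\geq\mu$, which belongs to $E_y$ for all $y\in A$. We argue by induction on $\nu$.

Suppose that $\nu\in G$ and $a=f(\nu)$ for some $f\in X(\nu)$, and take the least such $f$. For all large $y\in A$, case (a) applies with this $f$. Since $a\notin B$ and $\nu\in B$, we have $f\notin B$. The eventual value of $\lv_y(f)$ is below $\nu$, so the induction hypothesis finishes this case.

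Otherwise case (b) applies for all large $y\in A$. By \eqref{eq:coh} the sets $S_y$ end-extend one another, and so do their sets of checkpoints. If the checkpoints are bounded in $\sigma$, then the last checkpoint of $S_y$ is eventually constant, and so is $h(a,y)$. Suppose that they are unbounded. Then $u(z)<\otp(X(\nu)\cap\sigma)$ for each checkpoint $z$, and $X(\nu)$ is the increasing union of the corresponding sets $X_z(\nu)$. Hence
\[
\nu^+\cap\Hull(X(\nu)\cup\{\nu,a\})\subseteq\otp(X(\nu)\cap\sigma).
\]
Lemma~\ref{lem:rigid} now puts us in the case of the previous paragraph, a contradiction.
\end{proof}

\section{Applications to polarized and ordinary partition relations}

\subsection{Walking down from a bound}

We use Todor\v{c}evi\'c's walks \cite{Tod}. Fix a $\square_\nu$-sequence and let $x\leq\beta<\nu^+$. The walk from $\beta$ to $x$ has \emph{nodes} $\beta=\beta_0>\dots>\beta_n=x$, where $\beta_{p+1}=\min(C_{\beta_p}\setminus x)$. Its \emph{weights} are the ordinals $w_p=\otp(C_{\beta_p}\cap x)<\nu$, and its \emph{step in position} $p$ is the pair $(w_p,\beta_{p+1})$. Put
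\[
\tr(x,\beta)=\langle(w_p,\beta_{p+1})\mid p<n\rangle,\qquad\rho_0(x,\beta)=\langle w_p\mid p<n\rangle,\qquad\rho_2(x,\beta)=n .
\]
A superscript $\nu$ indicates the sequence $\vec C^\nu$, and we omit it when $\nu=\kappa$.

Walks from a fixed $\beta$ are \emph{monotone} in the following sense. Suppose that the walks to $x<x'$ have the same first $p$ steps. Then the walk to any point of $[x,x']$ begins with these steps. If both walks continue, the next weight for $x$ is at most the next weight for $x'$, with equality only if the next steps agree.

The first lemma is a form of the finiteness of the full lower trace \cite{Tod}.

\begin{lemma}\label{lem:pieces}
Let $\beta\leq\beta'<\nu^+$. Then $[0,\beta]$ can be partitioned into finitely many intervals $J$, each with finite sequences $q,q'$ such that for every $x\in J$ there is a sequence $v$ with
\[
\tr^\nu(x,\beta)=q\cat v\qquad\text{and}\qquad\tr^\nu(x,\beta')=q'\cat v .
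\]
\end{lemma}

\begin{proof}
Write $\beta\sim_J\beta'$ if such $q,q'$ exist. This relation is symmetric. It is transitive because two initial segments of one sequence are comparable.

We use induction on $\beta'$, and may assume $\beta<\beta'$. Let $\gamma$ be the largest limit point of $C^\nu_{\beta'}$ that is at most $\beta$, or $0$ if there is none. By coherence, $\tr^\nu(x,\beta')=\tr^\nu(x,\gamma)$ for $x<\gamma$. The set $C^\nu_{\beta'}\cap[\gamma,\beta]$ is finite. So $[\gamma,\beta]$ splits into finitely many intervals on which the first step from $\beta'$ is constant. We have thus covered $[0,\beta]$ by finitely many intervals $J$, each satisfying $\beta'\sim_J\gamma_J$ for some $\gamma_J<\beta'$. Apply the induction hypothesis to the pairs $\{\gamma_J,\beta\}$.
\end{proof}

\begin{lemma}\label{lem:collapse}
Let $y\in Z$ and $\nu\in E_y$, let $\pi$ be the collapse of $X=X_y(\nu)$, and let $x\leq\beta$ be ordinals with $\beta\in X$.
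\begin{enumerate}
\item If $x\in X$, then $\pi$ maps the nodes of the walk from $\beta$ to $x$ onto the nodes of the $\vec C^\nu$-walk from $\pi(\beta)$ to $\pi(x)$. The two walks have the same weights.
\item If $x^*$ is the least ordinal of $X$ with $x^*\geq x$, then $\rho_0(x,\beta)=\rho_0(x^*,\beta)\cat\rho_0(x,x^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (1) follows from Fact~\ref{fact:C}, since the weights lie in $X\cap\kappa=\nu$. For (2), suppose $\beta>x^*$. The set $C^\kappa_\beta\cap x^*$ belongs to $X$ and has order type below $\kappa$, so it is included in $X$. Hence it misses $[x,x^*)$. The walks from $\beta$ to $x$ and to $x^*$ therefore take the same first step, which lands in $X$. Continue by induction.
\end{proof}

Next we put sets of large order type into a canonical form. Homogenization of this kind is also central to \cite{FH}. Fix $k<\omega$ and write the elements of $[\kappa]^{k+1}$ as increasing tuples $\vec a=(a_0,\dots,a_k)$. An \emph{array} is a family $\langle K(\vec a)\mid\vec a\in[\kappa]^{k+1}\rangle$ of nonempty subsets of $Z$, its \emph{blocks}, such that $K(\vec a)$ lies entirely below $K(\vec a\,')$ when $\vec a$ precedes $\vec a\,'$ lexicographically. Its \emph{top} is the supremum $\sigma<\kappa^+$ of the union of the blocks. A \emph{subarray} is obtained by restricting to $[I]^{k+1}$ for some $I\in[\kappa]^\kappa$ and identifying $I$ with $\kappa$; it has the same top. For $\gamma>0$, a subset of $Z$ of order type $\gamma\cdot\kappa^{k+1}$ contains an array whose blocks have order type $\gamma$.

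\begin{definition}\label{def:canonical}
An array with top $\sigma$ is \emph{canonical} if the following hold. The set $\Lambda=\{\rho_2(x,\sigma)\mid x\in K(\vec a)\}$ does not depend on $\vec a$. Given $n\in\Lambda$, let $y_n(\vec a)$ be the first $x\in K(\vec a)$ with $\rho_2(x,\sigma)=n$, and let $w_p(\vec a)$, for $p<n$, be the weights of the walk from $\sigma$ to it. Then there are $p_0<\dots<p_k<n$, depending on $n$, such that:
\begin{enumerate}
\item for $l\leq k$, the first $p_l$ steps of this walk depend only on $\vec a\rest l$;
\item for $l\leq k$, the weight $w_{p_l}(\vec a)$ depends only on $\vec a\rest(l+1)$ and is strictly increasing in $a_l$;
\item the set $\{(p,p')\mid w_p(\vec a)<w_{p'}(\vec a)\}$ does not depend on $\vec a$.
\end{enumerate}
The \emph{shape} of the array consists of $\Lambda$ and, for each $n\in\Lambda$, the numbers $p_l$ and the set in (3).
\end{definition}

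There are at most $2^{\aleph_0}$ shapes. By (2), $w_{p_l}(\vec a)\geq a_l$ whenever $a_l$ is an infinite cardinal.

\begin{lemma}\label{lem:canonical}
Every array has a canonical subarray.
\end{lemma}

\begin{proof}
Call $(\vec a,\vec a\,')$ \emph{$l$-separated} if $\vec a\rest l=\vec a\,'\rest l$ and $a_k<a'_l$. By weak compactness, $\kappa\rightarrow(\kappa)^m_{2^{\aleph_0}}$ for every finite $m$. So we may assume that $\Lambda$ and the sets in (3) do not depend on $\vec a$. We may also assume that, for each $n\in\Lambda$ and $l\leq k$, the walks to $y_n(\vec a)$ and $y_n(\vec a\,')$ first differ in the same position $p_l$ for all $l$-separated pairs. Fix $n$.

Two tuples with the same first $l$ entries are $l$-separated from a common third one. This gives (1), and also $p_l\leq p_{l+1}$ for $l<k$. By monotonicity, $w_{p_l}(\vec a)<w_{p_l}(\vec a\,')$ for $l$-separated pairs. So $w_{p_l}$ is unbounded in $\kappa$ on the tuples with given first $l$ entries. On the tuples with given first $l+1$ entries it is bounded, by its value at any tuple with the same first $l$ entries and a larger next entry. Hence $p_l\neq p_{l+1}$, and $w_{p_l}$ depends only on $\vec a\rest(l+1)$. Finally, pass to the subarray given by the limit ordinals. Any two values of $a_l$ then come from an $l$-separated pair of the previous array, which completes (2).
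\end{proof}

The next lemma is where Theorem~\ref{thm:bounds} is used. It says that most $x$ can recover from $y$ the variable part of the walk to $y$ from the top of an array, although $h$ knows nothing about the array.

\begin{lemma}\label{lem:read}
Let $\langle K_\iota\mid\iota<\omega_1\rangle$ be canonical arrays, each lying below the later ones, with associated $\sigma_\iota$, $\Lambda_\iota$ and $y^\iota_n$. Let $F\subseteq[\kappa\setminus\omega]^k$ be finite and nonempty. Then for every $x$ below $K_0$ outside a set of order type less than $\Gamma$, there are $\iota<\omega_1$, $y^*\in Z$ and a bound $(\nu,\xi)$ for $y^*$ with the following properties. We write $\pi$ for the collapse of $X_{y^*}(\nu)$.

The top $\sigma_\iota$ belongs to $X_{y^*}(\nu)$. For each $n\in\Lambda_\iota$ there are $b<\omega$ and a sequence $q$ such that every $y=y^\iota_n(b,\vec b)$ with $\vec b\in F$ belongs to $X_{y^*}(\nu)$ and satisfies $h(x,y)=(\nu,\xi)$ and
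\begin{equation}\label{eq:read}
\tr^\nu(\pi(y),\xi)=q\cat\big(\tr^\nu(\pi(y),\pi(\sigma_\iota))\rest[p_0,n)\big).
\end{equation}
\end{lemma}

\begin{proof}
The set $A=\{y^\iota_n(b,\vec b)\mid\iota<\omega_1,\ n\in\Lambda_\iota,\ b<\omega,\ \vec b\in F\}$ has order type $\omega_1$. Choose $\mu<\kappa$ so that, for each $y\in A$, the set $X_y(\mu)$ contains all members of $A\cup\{\sigma_\iota\mid\iota<\omega_1\}$ below $y$. Apply Theorem~\ref{thm:bounds}, let $x$ be outside the exceptional set, and let $(\nu,\xi)$ be the eventual value of $h(x,\cdot)$ on $A$. Choose $\iota$ so that this value is taken from $K_\iota$ on, and choose $y^*\in A$ above $\sigma_\iota$. Then $\pi(\sigma_\iota)<\hgt_\nu(y^*)<\xi$.

Apply Lemma~\ref{lem:pieces} to $\pi(\sigma_\iota)$ and $\xi$, and fix $n$. One of the intervals contains $\pi(y^\iota_n(b,\vec b))$ for all large $b$ and all $\vec b\in F$. By Lemma~\ref{lem:collapse}(1), the walks from $\pi(\sigma_\iota)$ to these points share their first $p_0$ steps, and they differ in position $p_0$ for different $b$. So the initial segment that Lemma~\ref{lem:pieces} removes from them has length at most $p_0$. This gives \eqref{eq:read} for any large $b$.
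\end{proof}

We can now exhibit the failure of Galvin's property for order types. For $x<y$ with $y\in Z$, let $d(x,y)=\rho_2^\nu(\hgt_\nu(y),\xi)$ if $h(x,y)=(\nu,\xi)$. Let $d(x,y)=0$ if $h(x,y)$ is undefined.

\begin{theorem}\label{thm:galvin}
If $m<\omega$ and $H\subseteq Z$ has order type at least $\kappa^{m+2}$, then
\[
\otp\Big(\bigcap_{y\in H}\{x<y\mid d(x,y)\leq m\}\Big)<\Gamma .
\]
Consequently $\binom{\kappa^+}{\beta}\nrightarrow\binom{\kappa^\omega}{\Gamma}_\omega$ for every $\beta<\kappa^+$.
\end{theorem}

\begin{proof}
Let $k=m$. By Lemma~\ref{lem:canonical}, $H$ contains $\omega_1$ successive canonical arrays. Apply Lemma~\ref{lem:read} with any $F$. If $x<\min H$ is not exceptional, then \eqref{eq:read} gives $y\in H$ with $d(x,y)\geq n-p_0\geq k+1>m$. For the last assertion, identify $\kappa^+$ with $Z\setminus(\beta+1)$ and color $(y,x)$ by $d(x,y)$.
\end{proof}

\subsection{From countably many colors to two}

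The function $d$ shows only that the walk from the bound to $y$ is long. To get two colors we must locate the positions in which this walk varies. We choose $x$ from an array of the same shape as the array of $y$. The record weights of the walk to $x$ then mark these positions, provided that we count from the end. The coloring counts oscillations at the marked positions, in the spirit of \cite{Tod}.

\begin{definition}\label{def:osc}
Let $x<y$ be in $Z$. If $h(x,y)$ is undefined, put $\osc(x,y)=0$. Suppose $h(x,y)=(\nu,\xi)$. Let $x^*$ be the least ordinal of $X_y(\nu)\cup\{y\}$ with $x^*\geq x$, and let $\bar x=\otp(X_y(\nu)\cap x)$. Let $\xi=\xi_0>\dots>\xi_m$ be the nodes of the $\vec C^\nu$-walk from $\xi$ to $\hgt_\nu(y)$. For $i<m$ put
\[
T_i=\rho^\nu_0(\bar x,\xi_i)\cat\rho_0(x,x^*).
\]
Let $\tau_i$ be the $(m-i)$-th entry of $T_i$ from the end, the last entry counting as the first. The step in position $i$ is \emph{marked} if $\tau_i$ exists and exceeds all earlier entries of $T_i$. A marked step has sign $+$ if $\tau_i$ exceeds the weight of the step, and sign $-$ otherwise. List the signs of the marked steps in order. Then $\osc(x,y)$ is the number of times that a $+$ is immediately followed by a $-$ in this list.
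\end{definition}

Once $x$, $x^*$, $\bar x$ and $\nu$ are fixed, the marking and the sign of a step depend only on its starting node, its weight and its distance from the end of the walk.

\begin{theorem}\label{thm:osc}
If $1\leq r<\omega$ and $H\subseteq Z$ has order type at least $\Gamma\cdot\kappa^{2r+3}$, then $\osc``[H]^2$ contains $r+1$ consecutive integers.
\end{theorem}

\begin{proof}
Let $k=2r+1$. The set $H$ contains $\kappa$ successive canonical arrays with blocks of order type $\Gamma$. Among them choose arrays $K$ and $K_\iota$, for $\iota<\omega_1$, all of the same shape, with $K$ first and the $K_\iota$ in increasing order. We write $\sigma,y_n$ for the objects associated with $K$, and $\sigma_\iota,y^\iota_n$ for those associated with $K_\iota$. The set $\Lambda$ is common to all of them.

For each $\beta\in[\sigma,\kappa^+)$ fix a partition of $[0,\sigma]$ as in Lemma~\ref{lem:pieces} for the pair $\sigma\leq\beta$. Let $M(\beta)<\kappa$ exceed all the weights in the finitely many sequences $q'$ that come with it. There is a club of cardinals $\theta\in(\omega_2,\kappa)$ such that the following ordinals are below $\theta$, for all $\vec c\in[\theta]^{k+1}$, $n\in\Lambda$ and $\iota<\omega_1$:
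\begin{itemize}
\item the weights of the walk from $\sigma$ to $y_n(\vec c)$;
\item the weights of the walk from $\sigma_\iota$ to $y^\iota_n(\vec c)$, and $M(\beta)$ for each node $\beta$ of this walk.
\end{itemize}
From this club choose
\[
b_1^+<a_1<b_1^-<b_2^+<a_2<b_2^-<\dots<b_k^+<a_k .
\]
Here the superscripts are only labels. Let $\varepsilon=(\varepsilon_1,\dots,\varepsilon_k)$ range over the sequences of signs with $\varepsilon_l=+$ for all odd $l$. Put $\vec b^{\,\varepsilon}=(b_1^{\varepsilon_1},\dots,b_k^{\varepsilon_k})$, and let $F$ be the set of these tuples.

Call $\beta$ \emph{relevant} if it is a node of a walk from some $\sigma_\iota$ to some $y^\iota_n(b,\vec b)$ with $b<\omega$ and $\vec b\in F$. There are $\aleph_1$ relevant ordinals. So we can choose $a_0<\omega_2$ such that, for each relevant $\beta$, a single interval of the partition for $\beta$ includes all the blocks $K(\vec c)$ with $a_0\leq c_0<\omega_2$.

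Let $\vec a=(a_0,\dots,a_k)$. The block $K(\vec a)$ has order type $\Gamma$, so it contains an $x$ to which Lemma~\ref{lem:read} applies. Let $n=\rho_2(x,\sigma)\in\Lambda$ and $t=\rho_0(x,\sigma)$. Fix $\iota,y^*,\nu,\xi,\pi$ as in that lemma, and fix $b,q$ for this $n$. Let $p_0<\dots<p_k$ be the positions belonging to $n$, and put $p_{k+1}=n$.

\begin{claim}\label{claim:x}
The following hold.
\begin{enumerate}
\item The walks from $\sigma$ to $x$ and to $y_n(\vec a)$ have the same first $p_k$ steps.
\item If $1\leq l\leq k$, then $t_{p_l}\geq a_l$, and $t_p<b_l^+$ for $p<p_l$.
\item If $1\leq l<k$, then $t_p<b_l^-$ for $p<p_{l+1}$.
\item If $\beta$ is relevant, then $\rho_0(x,\beta)$ consists of entries below $M(\beta)$ followed by $t\rest[p',n)$, for some $p'\leq p_0$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
Whenever $a_{k-1}<a'<a_k$, the point $x$ lies between $y_n(\vec a\rest k,a')$ and $y_n(\vec a\rest k,a_k+1)$. Monotonicity gives (1). It also gives $t_{p_k}\geq w_{p_k}(\vec a\rest k,a')$ for all these $a'$, so $t_{p_k}\geq a_k$. The rest of (2), and (3), follow from (1), Definition~\ref{def:canonical} and the choice of the club.

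For (4), consider the interval of the partition for $\beta$ that contains $x$. It also contains points $y_n(\vec c)$ with different values of $c_0$. The walks from $\sigma$ to these points differ in position $p_0$. So the initial segment removed in Lemma~\ref{lem:pieces} has length at most $p_0$.
\end{proof}

Put $y^\varepsilon=y^\iota_n(b,\vec b^{\,\varepsilon})\in H$. We compute $\osc(x,y^\varepsilon)$. By \eqref{eq:coh}, the ordinal $x^*$ of Definition~\ref{def:osc} is the least ordinal of $X_{y^*}(\nu)$ with $x^*\geq x$, and $\bar x=\pi(x^*)$. Neither depends on $\varepsilon$. Also $\hgt_\nu(y^\varepsilon)=\pi(y^\varepsilon)$, so the walk in that definition is given by \eqref{eq:read}. We number the steps after $q$ by $p\in[p_0,n)$.

The length of this walk does not depend on $\varepsilon$, and neither do its steps before step $p_1$. So these steps contribute the same list of signs for every $\varepsilon$.

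\begin{claim}
Let $1\leq l\leq k$. Then step $p_l$ is marked, and every marked step $p\in[p_l,p_{l+1})$ has sign $\varepsilon_l$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\beta_0>\dots>\beta_n$ be the nodes of the walk from $\sigma_\iota$ to $y^\varepsilon$, and let $s=\rho_0(y^\varepsilon,\sigma_\iota)$. Let $p\in[p_l,p_{l+1})$. Since $p>p_0$, step $p$ starts at $\pi(\beta_p)$ and has weight $s_p$. By Lemma~\ref{lem:collapse}, the sequence that Definition~\ref{def:osc} attaches to this step is
\[
\rho_0(x^*,\beta_p)\cat\rho_0(x,x^*)=\rho_0(x,\beta_p).
\]
By Claim~\ref{claim:x}(4), its $(n-p)$-th entry from the end is $t_p$.

The node $\beta_{p_l}$ depends only on the first $l$ entries of $(b,\vec b^{\,\varepsilon})$, and these are below $b_l^+$. So $M(\beta_{p_l})<b_l^+$. By Claim~\ref{claim:x}, the entries of $\rho_0(x,\beta_{p_l})$ that precede $t_{p_l}$ are all below $b_l^+$, while $t_{p_l}\geq a_l$. Hence step $p_l$ is marked.

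Now suppose that step $p$ is marked. Then $p=p_l$ or $t_p>t_{p_l}$, so $t_p\geq a_l$. Assume first that $\varepsilon_l=+$. The weight $s_p$ depends only on the first $l+1$ entries of $(b,\vec b^{\,\varepsilon})$, which are below $a_l$. So $s_p<a_l\leq t_p$, and the sign is $+$.

Assume next that $\varepsilon_l=-$. Then $l<k$, so $p<p_k$, and $t_p,t_{p_l}$ are weights of the walk from $\sigma$ to $y_n(\vec a)$. Since $K$ and $K_\iota$ have the same shape, $s_p\geq s_{p_l}$. Therefore $s_p\geq b_l^->t_p$, and the sign is $-$.
\end{proof}

The list of signs for $(x,y^\varepsilon)$ thus consists of a fixed initial part, followed by nonempty runs of the signs $\varepsilon_1,\dots,\varepsilon_k$ in this order. Since $\varepsilon_l=+$ for odd $l$, there is a constant $m_0$ with
\[
\osc(x,y^\varepsilon)=m_0+|\{l\mid\varepsilon_l=-\}|
\]
for all $\varepsilon$. The signs at the $r$ even indices are arbitrary, so each of $m_0,\dots,m_0+r$ is attained.
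\end{proof}

\begin{corollary}\label{cor:general}
$\kappa^+\nrightarrow(\Gamma\cdot\kappa^5)^2_2$ and $\kappa^+\nrightarrow[\Gamma\cdot\kappa^\omega]^2_\omega$.
\end{corollary}

\begin{proof}
Identify $\kappa^+$ with $Z$. For the first relation, color a pair by the parity of $\osc$ and take $r=1$. For the second, color it by the exponent of $2$ in $\osc+1$. Each exponent occurs in every sufficiently long interval of positive integers.
\end{proof}

We now drop the standing assumption $(*)$ and state the results announced in the introduction.

\begin{corollary}\label{cor:measurable}
Let $U$ be a normal measure over $\kappa$.
\begin{enumerate}
\item If $V=L[U]$, then $\kappa^+\nrightarrow(\Omega\cdot\kappa^5)^2_2$ and $\kappa^+\nrightarrow[\Omega\cdot\kappa^\omega]^2_\omega$.
\item If $0^\dagger$ does not exist, then there is $\alpha<\kappa^+$ such that $\kappa^+\nrightarrow(\alpha)^2_2$ and $\kappa^+\nrightarrow[\alpha]^2_\omega$.
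\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:general} and Remark~\ref{rem:Gamma}, it remains only to verify $(*)$ in clause (2). This is well known. If $(\kappa^+)^{L[U]}<\kappa^+$, then $U\cap L[U]$ has size $\kappa$, so it belongs to the ultrapower of $V$ by $U$. By elementarity, some $\lambda<\kappa$ is measurable in an inner model. As there is a measurable cardinal above $\lambda$, it follows that $0^\dagger$ exists \cite[\S21]{Kan}.
\end{proof}

\begin{corollary}\label{cor:wc}
Suppose that $0^\sharp$ does not exist and that $\kappa$ is weakly compact. Then $\binom{\kappa^+}{\kappa}\nrightarrow\binom{\kappa^\omega}{\kappa}_\omega$, $\kappa^+\nrightarrow(\kappa^6)^2_2$ and $\kappa^+\nrightarrow[\kappa^\omega]^2_\omega$.
\end{corollary}

\begin{proof}
By a theorem of Kunen, the hypotheses imply $(\kappa^+)^L=\kappa^+$; see \cite[Chapter~18]{Jech}. So $(*)$ holds with $U=\emptyset$ and $\Gamma=\kappa$. Apply Theorem~\ref{thm:galvin} and Corollary~\ref{cor:general}.
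\end{proof}

Our bounds do not determine the exact point at which the ordinary relation fails. In $L[U]$ it lies between $\Omega$ and $\Omega\cdot\kappa^5$.

\begin{question}
What is the least $\alpha$ such that $\kappa^+\nrightarrow(\alpha)^2_2$, when $\kappa$ is the measurable cardinal of $L[U]$? What is it when $V=L$ and $\kappa$ is weakly compact?
\end{question}

\end{document}
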